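# Reconstruction of spacetimes from spectral triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a reconstruction theorem for commutative spectral triples in which the algebra need not be unital and the Dirac operator need not be self-adjoint or elliptic. Regularity, the order-one condition and Hermitian finiteness alone force the spectrum of the algebra to be a smooth manifold. No orientation cycle, dimension axiom, Dixmier trace or compact resolvent is assumed. We deduce spectral characterizations of pseudo-Riemannian manifolds of every signature and of time-oriented Lorentzian manifolds, without compactness or completeness hypotheses. We also deduce that Connes' five axioms of 1996 suffice for reconstruction in their original form.

## 1. Introduction

### Previous results

In [3], Connes proposed that commutative spectral triples satisfying certain axioms come from compact manifolds. The first five axioms are dimension, order one, regularity, orientability, and finiteness with absolute continuity. After earlier approaches by Rennie [14], who also considered complete noncompact spin manifolds, and by Rennie–Várilly [15], Connes proved the following [4, Theorems 1.1 and 1.2].

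> A unital commutative spectral triple satisfying the five axioms has algebra $C^\infty(X)$, with $X$ a compact oriented manifold, provided that the orientation cycle is antisymmetric and that either all endomorphisms of the smooth module are regular ("strong regularity") or the multiplicity is that of spinors.

Variants deduced from this theorem are due to Ćaćić [2] and Lord–Rennie–Várilly [12]. They concern compact, oriented, Riemannian geometries.

Pseudo-Riemannian spectral triples were introduced by Strohmaier [17], Paschke–Sitarz [13] and van den Dungen–Paschke–Rennie [7]; see also [1, 6, 8, 10]. These works show that suitable manifolds give triples. To my knowledge the converse has remained open; see the recent discussion in [9]. Applying Connes' theorem to a Wick rotation can only produce compact spacetimes, and these always contain closed timelike curves.

### The axioms

A *commutative triple* $(\mathcal A,\mathcal H,D)$ consists of:

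- a separable Hilbert space $\mathcal H$;
- a commutative $*$-algebra $\mathcal A\subset B(\mathcal H)$ such that $\mathcal A\mathcal H$ is dense and every finite subset of $\mathcal A$ has a unit in $\mathcal A$;
- a closed operator $D$ such that $\operatorname{dom}D\cap\operatorname{dom}D^*$ is dense.

Write $C_0(X)$ for the norm closure of $\mathcal A$, and $\mathcal A_{\mathbb R}$ for the self-adjoint part of $\mathcal A$. Inner products are linear in the second variable.

Following [7, 17], let $\Delta\ge0$ be the self-adjoint operator of the closed form $\frac12(\|D\xi\|^2+\|D^*\xi\|^2)$. Put $L=1+\Delta$ and $\Lambda=L^{1/2}$. Let $\mathcal H^s$ be the Sobolev scale with norms $\|\xi\|_s=\|\Lambda^s\xi\|$, and put
$$\mathcal H^\infty=\bigcap_s\mathcal H^s,\qquad \mathcal H^{-\infty}=\bigcup_s\mathcal H^s,\qquad \mathcal E=\mathcal A\mathcal H^\infty .$$
Let $\mathrm{OP}^0$ consist of the operators $P:\mathcal H^\infty\to\mathcal H^\infty$ such that $\operatorname{ad}_\Lambda^l(P)$ is bounded on $\mathcal H$ for all $l\ge0$. Put $\mathrm{OP}^m=\mathrm{OP}^0\Lambda^m$.

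**(R) Regularity.** For $a\in\mathcal A$, we have $a,[D,a]\in \mathrm{OP}^0$ and $Da\in \mathrm{OP}^1$.

**(O) Order one.** For $a,b\in\mathcal A$, we have $[[D,a],b]=0$.

**(F) Hermitian finiteness.** The module $\mathcal E$ has an $\mathcal A$-valued Hermitian form $(\cdot|\cdot)$ with $\langle\xi,\eta\rangle=\int(\xi|\eta)\,d\mu$ for some positive Radon measure $\mu$ on $X$. For each $a\in\mathcal A$ there are finitely many $\eta_i\in\mathcal E$ such that
$$a\xi=\sum_i(\eta_i|a\xi)\,\eta_i\qquad(\xi\in\mathcal E).$$

For unital $\mathcal A$ and self-adjoint $D$, (R) and (O) are Connes' axioms. In that case (F) is his fifth axiom [4, §2], with an arbitrary measure in place of the Dixmier trace.

For a triple in the sense of [7], $\Delta$ is the closure of the operator $\langle D\rangle^2$ of that paper, and smooth summability there implies $a,[D,a]\in\mathrm{OP}^0$. The requirement $Da\in\mathrm{OP}^1$ is additional. It is automatic when $D$ is self-adjoint.

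### Results

Manifolds are Hausdorff, second countable and without boundary. Dimension and signature may depend on the component.

**Theorem A.** *Suppose that a commutative triple satisfies* (R), (O) *and* (F). *Then $X$ is a smooth manifold and $\mathcal A=C_c^\infty(X)$. The measure $\mu$ is a smooth positive density, and there is a smooth Hermitian bundle $S$ with*
$$\mathcal E=C_c^\infty(X,S),\qquad \mathcal H=L^2(X,S,\mu).$$
*On $\mathcal E$, the operators $D$ and $D^*$ are first-order differential operators, and $\Delta$ is elliptic.*

Thus two of Connes' five axioms, and the supplementary hypotheses of [4], are not needed to obtain a manifold. In particular:

**Corollary B.** *Let a unital commutative spectral triple satisfy the five axioms in dimension $p\geq 1$, as listed in* [4, §2], *with no further hypothesis. Then $\mathcal A=C^\infty(X)$ for a compact oriented $p$-manifold $X$.*

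To state the pseudo-Riemannian theorem, we regard metrics as forms on the cotangent bundle. A *spacelike reflection* of a pseudo-Riemannian manifold $(M,g)$ is a bundle involution $r$ of $T^*M$ such that $g(r\cdot,\cdot)$ is symmetric and positive definite.

Call a triple *geometric* if it is unitarily equivalent to $(C_c^\infty(M),L^2(M,S,\mu),D)$ of the following kind. Here $S$ is a Hermitian bundle of positive rank and $\mu$ is a smooth positive density. The operator $D$ is a closed extension, between the minimal and maximal ones, of a first-order differential operator. Its symbol $c(df)=[D,f]$ satisfies
$$c(\omega)^2=-g(\omega,\omega),\qquad c(\omega)^*=-c(r\omega)\tag{1}$$
for a pseudo-Riemannian metric $g$ and a spacelike reflection $r$. The spinor triples of [7, §3] are geometric.

Let $\Omega_{\mathbb R}$ be the real span of the operators $a[D,b]$ with $a,b\in\mathcal A_{\mathbb R}$. Consider three further conditions.

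**(S)** The operators $\theta_{\eta,\zeta}:\xi\mapsto(\zeta|\xi)\eta$, for $\eta,\zeta\in\mathcal E$, belong to $\mathrm{OP}^0$.

**(P1)** The operator $(D^2-D^{*2})\,a\,L^{-1}$ is compact for every $a\in\mathcal A$.

**(P2)** The space $\Omega_{\mathbb R}$ is closed under adjoints.

Condition (S) is Connes' strong regularity. Condition (P1) is axiom 2b of [7], with $a$ placed on the right. Condition (P2) is modelled on Strohmaier's admissible fundamental symmetries [17].

**Theorem C.** *A commutative triple is geometric if and only if it satisfies* (R), (O), (F), (S), (P1) *and* (P2). *Every pseudo-Riemannian manifold arises in this way. Condition* (S) *may be omitted if the bundle of Theorem A has rank $2^{\lfloor n/2\rfloor}$ on each $n$-dimensional component.*

Lorentzian signature is selected by a time-orientation axiom of the type proposed in [1, 10, 13].

**(T)** There is a self-adjoint unitary $\beta$ such that $a\beta=\beta a\in\Omega_{\mathbb R}$ for all $a\in\mathcal A_{\mathbb R}$, and $D^*=-\beta D\beta$ on $\mathcal E$.

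The last identity says that $iD$ is symmetric for the Krein product $\langle\cdot,\beta\,\cdot\rangle$.

**Theorem D.** *A commutative triple satisfying* (R), (O), (F), (S) *and* (T) *is geometric. Its metric is Lorentzian, and $\beta=c(\tau)$ for a unit timelike one-form $\tau$. Every time-oriented Lorentzian manifold arises in this way. Again* (S) *may be omitted if the rank is $2^{\lfloor n/2\rfloor}$.*

Neither the Clifford relation nor the nondegeneracy of $g$ is assumed in these theorems. As in the Riemannian case, the axioms do not fix the zeroth-order part of $D$.

### Method

Connes takes his coordinates from the orientation cycle and controls their multiplicity through the dimension axiom and Voiculescu's theory. These tools are unavailable here. The proof has three steps.

1. Regularity yields a symbol calculus (§3).
2. The symbol at a point $x$ selects functions $a_1,\dots,a_n$. The residue of a zeta function shows that the only distributions near $x$ killed by the $a_k$ are Dirac masses at $x$ (§4).
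3. Unitary groups transport this statement to nearby level sets. A dimension count then shows that $(a_1,\dots,a_n)$ is a chart (§5).

The meromorphic continuation in step 2 adapts Higson's commutator method [11]. The idea of exponentiating first-order operators to build charts comes from [4].

## 2. Preliminaries

We use the following standard facts, valid for any self-adjoint $\Delta\geq 0$; see [5, Appendix B], [4, §§2 and 13] and [7, §2].

- The spaces $\mathrm{OP}^m$ form a filtered $*$-algebra. Each $P\in\mathrm{OP}^m$ is bounded $\mathcal H^{s+m}\to\mathcal H^s$ for all real $s$.
- For such $P$, we have $[\Lambda,P]\in\mathrm{OP}^m$, $[\Delta,P]\in\mathrm{OP}^{m+1}$ and $\Lambda^sP\Lambda^{-s}-P\in\mathrm{OP}^{m-1}$.
- An operator $P$ on $\mathcal H^\infty$ is in $\mathrm{OP}^m$ if $\operatorname{ad}_\Delta^l(P)\Lambda^{-m-l}$ is bounded for all $l\ge0$.
- Smooth functions of finitely many commuting self-adjoint elements of $\mathrm{OP}^0$ belong to $\mathrm{OP}^0$.

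Until the end of §5, assume (R), (O) and (F). Put $\mathfrak m_x=\{a\in\mathcal A:a(x)=0\}$. Every element of $\mathcal A$ has compact support, since a unit for it equals $1$ on its support.

**The bundle.** Each $\xi\in\mathcal E$ satisfies $a\xi=\xi$ for some $a$. Hence (F) gives $(\xi|\xi)=\sum|(\eta_i|\xi)|^2\ge0$. Let $S_x$ be the quotient of $\mathcal E$ by $\{\xi:(\xi|\xi)(x)=0\}$. The formula in (F) shows that
$$\xi\in\mathcal E,\quad \xi(x)=0\quad\Longrightarrow\quad \xi\in\mathfrak m_x\mathcal E.\tag{2}$$
On $\{a\ne0\}$, the matrix $(\eta_i|\eta_j)$ is a continuous projection whose range at $x$ is $S_x$. So $S$ is a continuous Hermitian bundle and $\mathcal H=L^2(X,S,\mu)$. Since $C_0(X)$ acts faithfully, $\mu$ has full support and every $S_x$ is nonzero.

An element of $\mathrm{OP}^0$ commuting with $\mathcal A$ preserves $\mathcal E$ and $\mathfrak m_x\mathcal E$. It is therefore a continuous bundle endomorphism, and adjoints and functional calculus can be computed pointwise.

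**Lemma 2.1** (cf. [4, §2] and [15]). *If $a\in\mathcal A$, $b_1,\dots,b_q\in\mathcal A_{\mathbb R}$ and $f\in C^\infty(\mathbb R^q)$, then $af(b)\in\mathcal A$.*

*Proof.* The operator $f(b)$ preserves $\mathcal E$, so $f(b)(\xi|\eta)\in\mathcal A$ for $\xi,\eta\in\mathcal E$. It remains to write $a$ as a sum of inner products. On $\{a\neq0\}$, the function $t=\sum(\eta_i|\eta_i)$ is the rank of $S$, and takes finitely many positive integer values. Choose a polynomial $p$ with $tp(t)=1$ there. Then $a=\sum(\eta_i|ap(t)\eta_i)$. ∎

Since $\mathcal A$ is dense in $C_0(X)$, it follows that $\mathcal A_{\mathbb R}$ contains cutoff functions equal to $1$ near any compact set and supported in any given neighbourhood of it.

**Distributions.** Elements of $\mathcal H^\infty$ are continuous sections of $S$, because their products with cutoffs lie in $\mathcal E$. For $\eta\in\mathcal E$, the map $\xi\mapsto(\eta|\xi)$ from the Fréchet space $\mathcal H^\infty$ to $C_0(X)$ has closed graph, because $\mu$ has full support. It is therefore continuous. So each $v\in S_x$ defines $\delta_v\in\mathcal H^{-\infty}$ by
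$$\langle\delta_v,\xi\rangle=(v|\xi(x)).$$
Put $F_x=\{\delta_v:v\in S_x\}\cong S_x$.

We say that $w\in\mathcal H^{-\infty}$ is *supported in* an open set $U$ if $w=\psi w$ for some $\psi\in\mathcal A$ with $\operatorname{supp}\psi\subset U$. When $U=X$, we say that $w$ is *compactly supported*. By (2),
$$w\text{ compactly supported},\quad\langle w,\mathfrak m_x\mathcal E\rangle=0\quad\Longrightarrow\quad w\in F_x.\tag{3}$$

Finally, $\theta_{\eta,\zeta}$ is bounded on $\mathcal H$ and preserves $\mathcal H^\infty$. By the closed graph theorem it is continuous on $\mathcal H^\infty$, even without (S). Its adjoint therefore acts on $\mathcal H^{-\infty}$ and commutes with $\mathcal A$.

## 3. A symbol calculus

Taking adjoints shows that (R) and (O) also hold for $D^*$. If $\chi a=a$, then (O) gives
$$(1-\chi)^2Da=(1-\chi)^2[D,a]=(1-\chi)[D,a](1-\chi)=0.$$
Hence $D$ preserves $\mathcal E$, and so does $D^*$. On $\mathcal E$ we thus have $\Delta=\frac12(D^*D+DD^*)$. These operators act on compactly supported distributions: if $w=\chi w$, set $Dw=(D\chi)w$, and likewise for $D^*$.

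Let $\mathcal D$ be the set of $P\in\bigcup_m\mathrm{OP}^m$ such that:

- $P=\chi P=P\chi$ for some $\chi\in\mathcal A$;
- all sufficiently long iterated commutators of $P$ with elements of $\mathcal A$ vanish.

This is a $*$-algebra containing $\mathcal A$. It is stable under multiplication on either side by $D$, $D^*$ and $\Delta$. Filter it by
$$\mathcal D_{-1}=0,\qquad \mathcal D_m=\mathcal D\cap\bigcap_{\varepsilon>0}\mathrm{OP}^{m+\varepsilon}\quad(m=0,1,2,\dots).$$
Define $W_a=-\frac12[\Delta,a]\in\mathrm{OP}^1$ and
$$\Gamma(a,b)=[W_a,b]=-\tfrac14\big(\{[D,a],[D^*,b]\}+\{[D,b],[D^*,a]\}\big)\in\mathrm{OP}^0,\tag{4}$$
where braces denote anticommutators. The map $\Gamma$ is symmetric and is a derivation in each variable. For $b\in\mathcal A_{\mathbb R}$ we have $W_b^*=-W_b$ and
$$\Gamma(b,b)=\tfrac12\big([D,b]^*[D,b]+[D^*,b]^*[D^*,b]\big).\tag{5}$$

Let $\Pi_j$ be the spectral projection of $\Lambda$ for $[2^j,2^{j+1})$, where $j\geq 0$.

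**Lemma 3.1.** *If $Q\in\mathrm{OP}^M$ for some $M$ and $\|Q\Pi_j\|=O(2^{jm})$, then $Q\in\mathrm{OP}^{m+\varepsilon}$ for every $\varepsilon>0$.*

*Proof.* Put $Q_l=\operatorname{ad}_\Lambda^l(Q)$. Apply Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ to $f(t)=e^{it\Lambda}Q_l\Pi_je^{-it\Lambda}$. It gives
$$\|Q_{l+1}\Pi_j\|^2\le4\|Q_l\Pi_j\|\,\|Q_{l+2}\Pi_j\|.$$
Hence the sequence
$$\omega_l=\max\Big(m,\ \limsup_{j\to\infty} j^{-1}\log_2\|Q_l\Pi_j\|\Big)$$
is convex. It is bounded above by $\max(m,M)$, so it is nonincreasing. Thus $\omega_l=m$ for all $l$. Summing over $j$ shows that every $Q_l\Lambda^{-m-\varepsilon}$ is bounded. ∎

**Proposition 3.2.** *For $a,b\in\mathcal A$ and $m\ge0$,*
$$[\Delta,\mathcal D_m]\subset\mathcal D_{m+1},\qquad [b,\mathcal D_m]\subset\mathcal D_{m-1},$$
$$[W_a,\mathcal D_m]\subset\mathcal D_m,\qquad [\Gamma(a,b),\mathcal D_m]\subset\mathcal D_{m-1}.$$
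*In particular, $\mathcal D_0$ consists of bundle endomorphisms, and every $\Gamma(a,b)$ is central in $\mathcal D_0$.*

*Proof.* The first inclusion is immediate. The last two follow from the first two by the Jacobi identity. For the second, we may take $b$ real. Then
$$e^{-i\lambda b}Le^{i\lambda b}=L-2i\lambda W_b+\lambda^2\Gamma(b,b).$$
In the $k$th power of this operator, the coefficient of $\lambda^l$ lies in $\mathrm{OP}^{2k-l}$. Suppose that $\xi=\Pi_j\xi$, $\rho\ge2^{j+1}$ and $-\rho\le\lambda\le\rho$. It follows that
$$\|e^{i\lambda b}\xi\|_s\le C_s\rho^s\|\xi\|$$
for $s=2k$, and then for all $s\ge0$ by interpolation.

Let $P\in\mathcal D_m$. The function $p(\lambda)=e^{-i\lambda b}Pe^{i\lambda b}\xi$ is a polynomial whose degree is bounded in terms of $P$ alone. On $[-\rho,\rho]$, its norm is at most $C_\varepsilon\rho^{m+\varepsilon}\|\xi\|$. Equivalence of norms on polynomials of bounded degree gives
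$$\|[P,b]\xi\|=\|p'(0)\|\le C'_\varepsilon\rho^{m-1+\varepsilon}\|\xi\|.$$
If $m=0$, let $\rho\to\infty$ to get $[P,b]=0$. If $m\ge1$, take $\rho=2^{j+1}$ and apply Lemma 3.1. ∎

## 4. Isolating a point

Fix $x\in X$. The matrices $\Gamma(a,b)(x)$, for $a,b\in\mathcal A_{\mathbb R}$, are Hermitian and commute. Choose a nonzero joint eigenspace $F\subset F_x$, and let $h(a,b)$ be the eigenvalue of $\Gamma(a,b)$ on $F$. By Proposition 3.2, $\mathcal D_0F=F$.

The form $h$ is positive semidefinite. By (5), $h(b,b)=0$ exactly when $[D,b]$ and $[D^*,b]$ vanish on $F$. So $h$ has finite rank $n$, possibly zero. Choose $a_1,\dots,a_n\in\mathcal A_{\mathbb R}$ with
$$h(a_k,a_l)=\delta_{kl},\qquad a_k(x)=0.$$
The second condition can be arranged by subtracting multiples of a cutoff $\chi$ equal to $1$ near $x$, since the derivation property gives $h(\chi,\cdot)=0$. Write $W_k=W_{a_k}$, and put
$$N=\{w\in\mathcal H^{-\infty}:a_1w=\dots=a_nw=0\}.$$

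The aim of this section is the following statement.

**Proposition 4.1.** *There is a neighbourhood $U$ of $x$ such that every $w\in N$ supported in $U$ belongs to $F_x$.*

### Derivatives of Dirac masses

Let $\mathcal J_m$ be the span of $\mathcal D_mF$. Thus $\mathcal J_{-1}=0$ and $\mathcal J_0=F$.

**Lemma 4.2.** *For $m\ge0$:*

1. *The elements of $\mathfrak m_x$ and the operators $\Gamma(a,b)-h(a,b)$ map $\mathcal J_m$ into $\mathcal J_{m-1}$.*
2. *The operator $L+\sum_kW_k^2$ maps $\mathcal J_m$ into $\mathcal J_{m+1}$.*
3. *The operator $\sum_ka_kW_k$ is diagonalizable on $\mathcal J_m/\mathcal J_{m-1}$, with eigenvalues among $-n,-n-1,\dots,-n-m$.*

*Proof.* (1) Each such operator $z$ kills $F$. Hence $zPu=[z,P]u$ for $P\in\mathcal D_m$ and $u\in F$, and Proposition 3.2 applies.

(2) Let $P\in\{D,D^*\}$ and $P'=P-\sum_kW_k[P,a_k]$. For $b\in\mathcal A_{\mathbb R}$ and $u\in F$,
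$$[P',b]u=[P,b']u,\qquad\text{where } b'=b-\sum_kh(a_k,b)a_k .$$
This vanishes because $h(b',b')=0$. Hence $\mathfrak m_xP'u=0$, and $P'u\in F_x$ by (3). Also $P'u\in\mathcal J_1$, so by part (1) it is killed by every $(\Gamma(a,b)-h(a,b))^2$. The matrices $\Gamma(a,b)(x)$ are Hermitian, so $P'u\in F$. We have shown that
$$Pu\equiv\sum_kW_k[P,a_k]u\pmod F.$$

Now let $Q\in\{D,D^*\}$. For a large enough cutoff $\chi$, we have $[Q,W_k]=[Q\chi,W_k]\in\mathcal D_1$. Applying the last congruence twice gives
$$QPu\equiv\sum_{k,l}W_kW_l[Q,a_l][P,a_k]u\pmod{\mathcal J_1}.$$
Since $[W_k,W_l]\in\mathcal D_1$, we may symmetrize in $k$ and $l$. By (4),
$$\Delta u\equiv-\sum_{k,l}W_kW_l\Gamma(a_k,a_l)u=-\sum_kW_k^2u\pmod{\mathcal J_1}.$$
This proves (2) for $m=0$. The general case follows from $[L+\sum W_k^2,\mathcal D_m]\subset\mathcal D_{m+1}$.

(3) On $\bigoplus_m\mathcal J_m/\mathcal J_{m-1}$, the $a_k$ act with degree $-1$ and the $W_k$ with degree $1$. They satisfy the Weyl relations
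$$[a_k,a_l]=[W_k,W_l]=0,\qquad [W_k,a_l]=\delta_{kl}.$$
The Euler operator $E=-\sum W_ka_k$ therefore satisfies
$$E(E-1)\cdots(E-m)=(-1)^{m+1}\sum_{k_0,\dots,k_m} W_{k_0}\cdots W_{k_m}a_{k_0}\cdots a_{k_m}.$$
The right side vanishes in degree $m$. Finally, $\sum a_kW_k=-n-E$. ∎

### A residue

**Lemma 4.3.** *There is $\xi_0\in\mathcal H^\infty$ such that $\xi_0(x)\ne0$ and $\langle w,b\xi_0\rangle=0$ for all $w\in N$ and $b\in\mathfrak m_x$.*

*Proof.* Let $\sigma=\inf\{s:F\subset\mathcal H^{-s}\}<\infty$. If $\sigma=-\infty$, take $\xi_0$ to be a nonzero $\delta_v\in F$. Then $\mathfrak m_x\xi_0=0$ and $(v|\xi_0(x))=\|\xi_0\|^2\ne0$. From now on, assume that $\sigma$ is finite.

*Step 1: an expansion.* For $b\in\mathcal A$, put $b^{(l)}=\operatorname{ad}_\Delta^l(b)\in\mathcal D\cap\mathrm{OP}^l$. Taylor's formula for $s\mapsto e^{-(t-s)L}be^{-sL}$ reads
$$be^{-tL}=\sum_{l<M}\frac{t^l}{l!}e^{-tL}b^{(l)}+\int_0^t\frac{(t-s)^{M-1}}{(M-1)!}e^{-(t-s)L}b^{(M)}e^{-sL}\,ds .$$
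One of $s$ and $t-s$ is at least $t/2$. So for $q\ge0$, the norm of the remainder from $\mathcal H^{-q}$ to $\mathcal H^q$ is $O(t^{M/2-q})$ as $t\to0$. It decays exponentially as $t\to\infty$. The Mellin transform gives, for large $\operatorname{Re}z$,
$$bL^{-z}=\sum_{l<M}\gamma_l(z)L^{-z-l}b^{(l)}+R_M(z),\qquad\gamma_l(z)=\frac{z(z+1)\cdots(z+l-1)}{l!}.\tag{6}$$
Here $R_M(z):\mathcal H^{-q}\to\mathcal H^q$ is holomorphic for $\operatorname{Re}z>q-M/2$. Below we always take $M$ so large that the remainder is holomorphic on the half-plane under consideration.

*Step 2: meromorphic continuation.* Fix $\alpha\in\mathbb R$, and let $N_\alpha$ be the closed subspace $N\cap\mathcal H^{-\alpha}$ of $\mathcal H^{-\alpha}$. For $j\in\mathcal J_m$, define an element of the antidual of $N_\alpha$ by
$$Z_j(z):w\longmapsto\langle w,L^{-z}j\rangle .$$
Since $j\in\mathcal H^{-\sigma-m-\varepsilon}$ for every $\varepsilon>0$, the function $Z_j$ is holomorphic for $2\operatorname{Re}z>\alpha+\sigma+m$. We prove the following by induction on $d\ge0$.

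> For all $m\ge0$ and $j\in\mathcal J_m$, the function $Z_j$ extends meromorphically to $2\operatorname{Re}z>\alpha+\sigma+m-d$, with no poles in $2\operatorname{Re}z>n+m$.

The case $d=0$ is clear. Assume the statement for $d$, and fix $m$. Call a function *good* if it extends meromorphically to $2\operatorname{Re}z>\alpha+\sigma+m-d-1$ with no poles in $2\operatorname{Re}z>n+m-1$. By the induction hypothesis,
$$Z_{j'}(z+l)\text{ is good whenever }j'\in\mathcal J_{m'}\text{ and }m'-2l\le m-1.\tag{7}$$

By Lemma 4.2(3) and linearity, we may assume that
$$\sum_k a_kW_kj\equiv-(n+e)j \pmod{\mathcal J_{m-1}}$$
for an integer $e$ with $0\le e\le m$. For $w\in N_\alpha$ we have
$$0=\sum_k\langle w,a_kL^{-z}W_kj\rangle .$$
Expand the right side by (6), and use (7) on each term.

- The term $l=0$ is $-(n+e)Z_j(z)$ plus a good function.
- By Lemma 4.2(2), $\sum a_k^{(1)}W_kj=-2\sum W_k^2j\equiv2Lj$ modulo $\mathcal J_{m+1}$. So the term $l=1$ is $2zZ_j(z)$ plus a good function.
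- For $l\ge2$, we have $a_k^{(l)}W_kj\in\mathcal J_{m+l+1}$ and $(m+l+1)-2l\le m-1$. These terms are good.

Therefore
$$(2z-n-e)Z_j(z)\ \text{ is good},\tag{8}$$
which completes the induction. In particular, every $Z_j$ is meromorphic on $\mathbb C$.

For $u\in F$ we have $m=e=0$. Then (8) shows that $Z_u$ has at most a simple pole at $n/2$. Moreover, when $d=0$, all the terms of type (7) are holomorphic on the half-plane in question. Hence
$$(2z-n)Z_u(z)\ \text{ is holomorphic for }\ 2\operatorname{Re}z>\alpha+\sigma-1.\tag{9}$$

*Step 3: the residue.* Since $F$ is finite-dimensional, we can choose $u\in F$ with $\inf\{s:u\in\mathcal H^{-s}\}=\sigma$. Define
$$\ell(w)=\operatorname*{Res}_{z=n/2}\langle w,L^{-z}u\rangle\qquad(w\in N).$$
By Step 2, $\ell$ is well defined and is continuous on every $N_\alpha$.

We claim that $\ell(u)\neq0$. The function $\langle u,L^{-z}u\rangle$ equals $\int_1^\infty\lambda^{-z}\,d\nu(\lambda)$ for a positive measure $\nu$, and its abscissa of convergence is $\sigma$. By Landau's theorem [18, Theorem II.5b], such an integral is singular at the real point of its line of convergence. On the other hand, (9) with $\alpha=\sigma+\frac12$ shows that $(2z-n)\langle u,L^{-z}u\rangle$ is holomorphic for $\operatorname{Re}z>\sigma-\frac14$. It follows that $\sigma=n/2$ and $\ell(u)\ne0$.

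Next, let $b\in\mathfrak m_x$ and $w\in N$. Expand $\langle w,bL^{-z}u\rangle$ by (6). The term $l=0$ vanishes because $bu=0$. For $l\ge1$ we have $b^{(l)}u\in\mathcal J_l$, so $Z_{b^{(l)}u}(z+l)$ has no poles in $2\operatorname{Re}z>n-l$. Thus there is no pole at $n/2$, and $\ell(\mathfrak m_xN)=0$.

*Step 4: representation by a smooth vector.* The Krein–Šmulian theorem says that a convex subset of the dual of a Fréchet space is weak-$*$ closed if its intersection with the polar of each neighbourhood of zero is weak-$*$ closed [16, IV.6.4]. The intersection of $\ker\ell$ with a closed ball of $\mathcal H^{-\alpha}$ is closed, bounded and convex in that Hilbert space, hence weakly compact. So $\ker\ell$ is weak-$*$ closed in $\mathcal H^{-\infty}$.

Since $u\notin\ker\ell$, the Hahn–Banach theorem gives $\xi_0\in\mathcal H^\infty$ that annihilates $\ker\ell$ and has $\langle u,\xi_0\rangle\ne0$. Then $\xi_0(x)\neq0$, and $\xi_0$ annihilates $\mathfrak m_xN$. ∎

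*Proof of Proposition 4.1.* By Lemma 2.1 there is $\zeta\in\mathcal E$ with $(\zeta|\xi_0)=1$ on a neighbourhood $U$ of $x$. Let $w\in N$ be supported in $U$. For $b\in\mathfrak m_x$ and $\eta\in\mathcal E$,
$$\langle w,b\eta\rangle=\langle w,\theta_{\eta,\zeta}\,b\xi_0\rangle=\langle\theta_{\eta,\zeta}^*w,b\xi_0\rangle=0,$$
because $\theta_{\eta,\zeta}^*w\in N$. Now apply (3). ∎

We chose the $a_k$ using one joint eigenspace. They work for all of them.

**Corollary 4.4.** *Let $F'\subset F_x$ be any nonzero joint eigenspace, with form $h'$. Then the matrix $(h'(a_k,a_l))$ is positive definite.*

*Proof.* Suppose that $b\in\mathcal A_{\mathbb R}$ satisfies $h'(b,a_k)=0$ for all $k$. Take $0\ne u'\in F'$ and put $w=W_bu'$. For $f\in\mathcal A_{\mathbb R}$,
$$(f-f(x))w=-h'(b,f)u'.$$
Taking $f$ to be a cutoff shows that $w$ is supported in $U$. Taking $f=a_k$ shows that $w\in N$. Hence $w\in F_x$, the left side vanishes for every $f$, and $h'(b,\cdot)=0$.

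Thus the $a_k$ span $\mathcal A_{\mathbb R}/\ker h'$, and $\operatorname{rank}h'\le n$. Exchanging the roles of $F$ and $F'$ gives equality. So the $a_k$ form a basis of $\mathcal A_{\mathbb R}/\ker h'$. ∎

## 5. Proof of Theorem A

We keep the notation of §4 and write $a=(a_1,\dots,a_n):X\to\mathbb R^n$.

### Translation operators

By Corollary 4.4 we may shrink $U$ so that, over $U$, the joint eigenvalues of the commuting family $(\Gamma(a_k,a_l))$ lie in a compact set of positive definite matrices. We may also assume that $S$ has constant rank on $U$.

Smooth functional calculus gives self-adjoint $K^{kl}\in\mathrm{OP}^0$ that commute with $\mathcal A$ and with all values of $\Gamma$, and satisfy $\sum_lK^{kl}\Gamma(a_l,a_m)=\delta_{km}$ over $U$. Set
$$V_k=\tfrac12\sum_l(K^{kl}W_l+W_lK^{kl})\in\mathrm{OP}^1.$$
Then $V_k^*=-V_k$. For $b\in\mathcal A$, the operator $[V_k,b]=\sum_lK^{kl}\Gamma(a_l,b)$ is a bounded bundle endomorphism. In particular,
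$$[V_k,a_l]=\delta_{kl}\quad\text{over }U.\tag{10}$$

The next lemma combines standard commutator and exponential-weight arguments.

**Lemma 5.1.** *Each $V=V_k$ generates a unitary group $e^{tV}$ that acts as a strongly continuous group on every $\mathcal H^s$. For every neighbourhood $O$ of $x$, there are a neighbourhood $O'$ of $x$ and $\varepsilon>0$ with the following property: if $w$ is supported in $O'$ and $|t|<\varepsilon$, then $e^{tV}w$ is supported in $O$.*

*Proof.* Let $V_\rho=1_{[1,\rho]}(\Lambda)\,V\,1_{[1,\rho]}(\Lambda)$. Since $V$ is skew-symmetric and $\Lambda^sV\Lambda^{-s}-V$ is bounded, Gronwall's inequality gives
$$\|e^{tV_\rho}\|_{\mathcal H^s\to\mathcal H^s}\le e^{C_s|t|}$$
uniformly in $\rho$. Also $\|V-V_\rho\|_{\mathcal H^{s+2}\to\mathcal H^s}=O(1/\rho)$. By Duhamel's formula, the groups $e^{tV_\rho}$ converge strongly on every $\mathcal H^s$, locally uniformly in $t$. Their limit is the required group.

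Choose $\psi,f,\chi\in\mathcal A_{\mathbb R}$ supported in $O$, with $f\psi=\psi$, $\chi f=f$, and $\psi=1$ on a neighbourhood $O'$ of $x$. Put $\kappa=\|[V,f]\|$. Since $e^{-\lambda f}Ve^{\lambda f}=V+\lambda[V,f]$, we have
$$\|e^{-\lambda f}e^{tV}e^{\lambda f}\|\le e^{\lambda\kappa|t|}\qquad(\lambda>0).$$
On the other hand,
$$(1-\chi)e^{tV}\psi=e^{-\lambda}(1-\chi)\,e^{-\lambda f}e^{tV}e^{\lambda f}\,\psi .$$
Letting $\lambda\to\infty$ shows that $(1-\chi)e^{tV}\psi=0$ when $\kappa|t|<1$. This identity extends to $\mathcal H^{-\infty}$ by continuity. ∎

For $y\in\mathbb R^n$, put $\Phi_y=e^{y_1V_1}\cdots e^{y_nV_n}$. Apply Lemma 5.1 $n$ times. We obtain an open neighbourhood $O\subset U$ of $x$ and $\varepsilon>0$ such that any product of at most $n$ of the operators $e^{tV_k}$, with $|t|<\varepsilon$, maps distributions supported in $O$ to distributions supported in $U$.

As long as $e^{tV_k}w$ is supported in $U$, (10) gives
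$$\frac d{dt}\big(e^{-tV_k}a_le^{tV_k}w\big)=-\delta_{kl}w .$$
Let $B=\{y\in\mathbb R^n:|y|<\varepsilon\}$. For $w$ supported in $O$ and $y\in B$, it follows that
$$a_l\Phi_yw=\Phi_y(a_l-y_l)w,\qquad (a_l-y_l)\Phi_y^{-1}w=\Phi_y^{-1}a_lw.\tag{11}$$
Decreasing $\varepsilon$, we may also assume that the elements of $\Phi_y^{-1}F_x$ are supported in $O$ for all $y\in B$.

### The chart

Put $O_x=O\cap a^{-1}(B)$. We show that $a:O_x\to B$ is a chart.

*Injectivity.* Let $x'\in O_x$ and $y=a(x')$. By (11), the elements of $\Phi_yF_{x'}$ belong to $N$. They are supported in $U$, so Proposition 4.1 gives $\Phi_yF_{x'}\subset F_x$. The two spaces have the same dimension, whence
$$F_{x'}=\Phi_y^{-1}F_x.\tag{12}$$
The space $F_{x'}$ determines $x'$. So $y$ determines $x'$.

*Surjectivity.* Let $y\in B$ and $0\ne u\in F_x$. The distribution $w=\Phi_y^{-1}u$ is nonzero, and by (11) it is killed by every $a_l-y_l$. Write $w=\psi w$ with $\operatorname{supp}\psi\subset O$. If $a$ omitted the value $y$ on $O$, Lemma 2.1 would give $f\in\mathcal A$ with $\psi=f\sum_l(a_l-y_l)^2$. Then $w=0$, a contradiction.

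*Smoothness.* Let $b\in\mathcal A$ and $0\neq u\in F_x$. By (12), for every $\xi\in\mathcal H^\infty$,
$$\langle\Phi_y^{-1}u,b\xi\rangle=b(a^{-1}(y))\,\langle\Phi_y^{-1}u,\xi\rangle .$$
Both pairings are smooth in $y$, because the groups act on every $\mathcal H^s$ and their generators have order one. Near any given $y$, we can choose $\xi$ so that the pairing on the right is nonzero. Thus $b\circ a^{-1}$ is smooth on $B$. Since $\mathcal A$ determines the topology of $X$, the map $a^{-1}$ is continuous.

The point $x$ was arbitrary, so these charts cover $X$. Their transition maps are smooth because their coordinates belong to $\mathcal A$. We have shown that $\mathcal A\subset C_c^\infty(X)$. Conversely, a smooth function compactly supported in a chart has the form $\chi f(a)$ with $\chi\in\mathcal A$, so it belongs to $\mathcal A$ by Lemma 2.1. A finite partition of unity gives $\mathcal A=C_c^\infty(X)$.

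### The remaining assertions

The projections $(\eta_i|\eta_j)$ now have smooth entries. So $S$ is a smooth Hermitian bundle, and (F) gives $\mathcal E=C_c^\infty(X,S)$.

By (O), $f\mapsto[D,f](x)$ is a derivation at $x$, so it depends only on $df(x)$. The identity $D(f\xi)=fD\xi+[D,f]\xi$ then shows that $D$ is a first-order differential operator with smooth coefficients. The same holds for $D^*$.

The principal symbol of $\Delta$ at $df$ is $\Gamma(f,f)$. By Corollary 4.4, it is positive definite wherever $df\neq0$. Thus $\Delta$ is elliptic.

The trace of this symbol is a Riemannian metric. Hence each component of $X$ is metrizable, and so second countable. There are only countably many components because $\mathcal H$ is separable.

It remains to treat $\mu$. Work in a small connected chart, and choose $\xi\in\mathcal E$ with $(\xi|\xi)=1$ there. For real $f$ compactly supported in the chart, (10) gives $[V_k,f]=\partial_kf$. Hence
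$$\int\partial_kf\,d\mu=\langle\xi,[V_k,f]\xi\rangle=-\int f\cdot2\operatorname{Re}(\xi|V_k\xi)\,d\mu .$$
So $\partial_k\mu=\varphi_k\mu$ in the sense of distributions, with smooth functions $\varphi_k$. Iterating this equation in local Sobolev spaces shows that $\mu$ has a smooth density. If the density vanished at one point, uniqueness for ordinary differential equations would make it vanish on the whole chart. This is impossible, since $\mu$ has full support. Theorem A is proved. ∎

## 6. Orientation, metric and signature

Under the hypotheses of Theorem A, write $c(df)=[D,f]$, and regard $\Gamma$ as a form on real covectors. Then
$$\Gamma(\omega,\omega)=\tfrac12\{c(\omega),c(\omega)^*\}.\tag{13}$$
By ellipticity, $c$ is injective on real covectors. Also, $\Omega_{\mathbb R}$ is the image under $c$ of the compactly supported real one-forms.

By Proposition 3.2, each fibre $S_x$ is an orthogonal sum of joint eigenspaces of $\Gamma$, which we call *blocks*. Each block is invariant under all $c(\omega)$ and $c(\omega)^*$. On a block, $\Gamma$ is a scalar positive definite form $h$.

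### Proof of Corollary B

By Theorem A, $X$ is a compact manifold, $\mathcal A=C^\infty(X)$, and $D$ is elliptic of order one. The dimension axiom says that the $k$th characteristic value of the resolvent of $D$ is $O(k^{-1/p})$. By Weyl's law, every component of $X$ has dimension at most $p$.

The orientability axiom provides a Hochschild cycle $\sum a^0\otimes\dots\otimes a^p$ for which $\sum a^0[D,a^1]\cdots[D,a^p]$ is invertible. So the tensor
$$t=\sum a^0\,da^1\otimes\dots\otimes da^p$$
vanishes nowhere.

We check that $t$ is antisymmetric. Vector fields $v_1,\dots,v_p$ are Hochschild 1-cocycles on $\mathcal A$ with values in $\mathcal A$. The composite operator $v_iv_{i+1}$ has coboundary $-(v_i\smile v_{i+1}+v_{i+1}\smile v_i)$. Therefore
$$v_1\smile\dots\smile(v_i\smile v_{i+1}+v_{i+1}\smile v_i)\smile\dots\smile v_p$$
is a coboundary, and it pairs to zero with the cycle. Thus $t$ is a nowhere vanishing complex $p$-form, and $X$ has pure dimension $p$.

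To obtain a real form, fix a point and a block, and choose an $h$-orthonormal basis $e_1,\dots,e_p$ of covectors. Write $t=\lambda\, e_1\wedge\dots\wedge e_p$ at that point. Since $D$ is self-adjoint, $c(\omega)^2=-h(\omega,\omega)$ on the block. The cycle therefore acts there as a positive multiple of $\lambda\,c(e_1)\cdots c(e_p)$. By the orientability axiom, this operator has square $1$. Hence $(-1)^{p(p+1)/2}\lambda^2>0$. So $i^{p(p+1)/2}t$ is a real nowhere vanishing $p$-form, and it orients $X$. ∎

### Proof of Theorem C

*The axioms imply that the triple is geometric.* By (P2) and the injectivity of $c$, there is a unique smooth real bundle map $r$ with $c(\omega)^*=-c(r\omega)$. Taking adjoints gives $r^2=1$.

Let $f\in\mathcal A_{\mathbb R}$ and $\xi\in\mathcal E$. As $\lambda\to\infty$, the vectors $\xi_\lambda=\lambda^{-2}e^{i\lambda f}\xi$ are bounded in $\mathcal H^2$ and tend to zero in $\mathcal H$. So $L\xi_\lambda\to0$ weakly. Condition (P1), with $a\xi=\xi$, gives $(D^2-D^{*2})\xi_\lambda\to0$ in norm. The leading term in $\lambda$ yields
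$$c(\omega)^2=c(\omega)^{*2}\qquad\text{for every real covector }\omega.$$

Write $\omega=\omega_++\omega_-$ with $r\omega_\pm=\pm\omega_\pm$. Then $c(\omega_+)$ is skew-Hermitian and $c(\omega_-)$ is Hermitian. The last identity says that they anticommute. Together with (13), this gives
$$\Gamma(\omega,\omega)=-c(\omega_+)^2+c(\omega_-)^2,\qquad c(\omega)^2=c(\omega_+)^2+c(\omega_-)^2.$$
So the two eigenspaces of $r$ are $\Gamma$-orthogonal, and $c(\omega)^2=-\Gamma(r\omega,\omega)$. On each block, (1) therefore holds with the nondegenerate symmetric form $g=h(r\cdot,\cdot)$.

It remains to see that each fibre has only one block. If (S) holds, every $\theta_{\eta,\zeta}$ belongs to $\mathcal D_0$, and so commutes with $\Gamma$ by Proposition 3.2. These operators span $\operatorname{End}S_x$, so $\Gamma$ is scalar. Alternatively, each block is a nonzero module for the Clifford algebra of a nondegenerate $n$-dimensional form, so it has dimension at least $2^{\lfloor n/2\rfloor}$. If that is the rank of $S$, there is again only one block. In either case $g=\Gamma(r\cdot,\cdot)$ is a smooth pseudo-Riemannian metric with spacelike reflection $r$.

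Finally, $D$ extends a differential operator on $\mathcal E$, and $D^*$ extends its formal adjoint. So $D$ lies between the minimal and maximal extensions.

*Geometric triples satisfy the axioms.* Here $\Delta$ is a self-adjoint extension of a differential operator whose principal symbol $g(r\omega,\omega)$ is scalar and positive definite. Interior elliptic regularity gives continuous inclusions $\mathcal H^k\subset H^k_{\mathrm{loc}}(M,S)$ for even $k\geq 0$. Interpolation gives them for all $k\ge0$. Hence $\mathcal E=C_c^\infty(M,S)$.

Let $P$ be a compactly supported differential operator of order $m$. Since the symbol of $\Delta$ is scalar, $\operatorname{ad}_\Delta^l(P)$ has order at most $m+l$. So $\operatorname{ad}_\Delta^l(P)\Lambda^{-m-l}$ is bounded, and $P\in\mathrm{OP}^m$. This proves (R) and (S).

Conditions (O) and (P2) are clear. For (F), choose finitely many real cutoffs with $\sum\phi_\alpha^2=1$ on $\operatorname{supp}a$, each supported where $S$ has an orthonormal frame $(e_{\alpha i})$. Then use the sections $\phi_\alpha e_{\alpha i}$. By (1), the operator $(D^2-D^{*2})a$ has order at most one, so Rellich's theorem gives (P1).

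*Every manifold occurs.* Any $(M,g)$ has a spacelike reflection $r$, namely the sign of $g$ relative to an auxiliary Riemannian metric. Give $S=\bigwedge T^*_{\mathbb C}M$ the Hermitian metric induced by $g(r\cdot,\cdot)$. Then $c(\omega)=\omega\wedge{}-\iota_\omega$, with contraction taken using $g$, satisfies (1). Take $D$ to be the closure of $c\circ\nabla$ for any connection $\nabla$. ∎

### Proof of Theorem D

By (T) and the injectivity of $c$, we have $\beta=c(\tau)$ for a smooth real one-form $\tau$. Taking symbols in $D^*=-\beta D\beta$ gives $c(\omega)^*=\beta c(\omega)\beta$. Polarizing (13), we obtain
$$\Gamma(\tau,\omega)=\tfrac14\{\beta,\ c(\omega)+\beta c(\omega)\beta\}=\tfrac12\{\beta,c(\omega)\}.$$

Fix a block. Then $h(\tau,\tau)=1$. If $h(\tau,\omega_0)=0$, then on this block $c(\omega_0)$ anticommutes with $\beta$, and so is skew-Hermitian. By (13),
$$c(\omega_0+t\tau)^2=-h(\omega_0,\omega_0)+t^2 .$$
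Thus (1) holds on the block, with $r$ the $h$-orthogonal reflection that reverses $\tau$, and with the Lorentzian form $g=h(r\cdot,\cdot)$. We have $g(\tau,\tau)=-1$. As in Theorem C, either (S) or the rank hypothesis leaves only one block. So the triple is geometric, and $\tau$ is a time orientation.

Conversely, let $(M,g)$ be a time-oriented Lorentzian manifold. Choose a unit timelike one-form $\tau$ defining the time orientation, and let $r$ be the $g$-orthogonal reflection that reverses $\tau$. Take a differential operator $D_0$ whose symbol satisfies (1), as constructed above, and put $\beta=c(\tau)$. Then $\beta$ is a self-adjoint unitary and $c(\omega)^*=\beta c(\omega)\beta$. With $D_0^\dagger$ the formal adjoint, the operator
$$D=\tfrac12\big(D_0-\beta D_0^\dagger\beta\big)$$
has the same symbol as $D_0$ and satisfies $D^\dagger=-\beta D\beta$. Its closure defines a geometric triple satisfying (T). ∎

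### Two hypotheses that cannot be dropped

*In* (F), *projectivity alone is not enough.* Restrict $d+d^*$ on the round sphere $S^2$ to the forms invariant under the group $O(2)$ fixing the poles. Let $\mathcal A\cong C^\infty[-1,1]$ be the algebra of invariant functions, with $z$ the height function. Conditions (R) and (O) hold, and $\mathcal H^\infty=\mathcal A\oplus\mathcal A\,dz$ is free. Yet $X=[-1,1]$ has a boundary. Condition (F) fails because the Hermitian form degenerates at the poles.

*In Theorem C, some hypothesis such as* (S) *is needed to obtain a single metric.* The direct sum of the Dirac operators of two different Riemannian metrics on a compact spin manifold satisfies all the other conditions.

## References

1. F. Besnard, *On the definition of spacetimes in noncommutative geometry: part II*, arXiv:1611.07842.
2. B. Ćaćić, *A reconstruction theorem for almost-commutative spectral triples*, arXiv:1101.5908.
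3. A. Connes, *Gravity coupled with matter and the foundation of non-commutative geometry*, Comm. Math. Phys. 182 (1996), 155–176.
4. A. Connes, *On the spectral characterization of manifolds*, J. Noncommut. Geom. 7 (2013), 1–82.
5. A. Connes and H. Moscovici, *The local index formula in noncommutative geometry*, Geom. Funct. Anal. 5 (1995), 174–243.
6. K. van den Dungen, *Families of spectral triples and foliations of space(time)*, arXiv:1711.07299.
7. K. van den Dungen, M. Paschke and A. Rennie, *Pseudo-Riemannian spectral triples and the harmonic oscillator*, arXiv:1207.2112.
8. K. van den Dungen and A. Rennie, *Indefinite Kasparov modules and pseudo-Riemannian manifolds*, arXiv:1503.06916.
9. S. Farnsworth, F. Finster, C. F. Paganini and T. P. Singh, *Causal fermion systems, non-commutative geometry and generalized trace dynamics*, arXiv:2603.05018.
10. N. Franco, *Temporal Lorentzian spectral triples*, arXiv:1210.6575.
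11. N. Higson, *Meromorphic continuation of zeta functions associated to elliptic operators*, Contemp. Math. 365 (2004), 129–142.
12. S. Lord, A. Rennie and J. C. Várilly, *Riemannian manifolds in noncommutative geometry*, arXiv:1109.2196.
13. M. Paschke and A. Sitarz, *Equivariant Lorentzian spectral triples*, arXiv:math-ph/0611029.
14. A. Rennie, *Noncommutative spin geometry*, PhD thesis, University of Adelaide, 2001.
15. A. Rennie and J. C. Várilly, *Reconstruction of manifolds in noncommutative geometry*, arXiv:math/0610418.
16. H. H. Schaefer, *Topological Vector Spaces*, Springer, 1971.
17. A. Strohmaier, *On noncommutative and semi-Riemannian geometry*, arXiv:math-ph/0110001.
18. D. V. Widder, *The Laplace Transform*, Princeton University Press, 1941.
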